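# First-order definability of regular tree languages is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a regular language of finite trees is definable in first-order logic with the ancestor relation. This answers a question posed by Thomas in 1984. The same holds for every class of tree languages between first-order logic and first-order logic with unary transitive closure. These classes include chain logic, first-order logic with modular counting, and tree-walking automata with nested pebbles. The corresponding separation problems are also undecidable. The proof encodes a stack of nested pebbles in a tree and eliminates the pebbles one level at a time.

## 1. Introduction

Let $\mathcal C$ be a class of tree languages. The *definability problem* for $\mathcal C$ asks whether a regular tree language, given by an automaton, belongs to $\mathcal C$. The *separation problem* asks, for regular $L_0,L_1$, whether some language in $\mathcal C$ contains $L_1$ and is disjoint from $L_0$.

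We write FO for first-order logic with labels, the child relations and the ancestor relation. We write TC for its extension by unary transitive closure $\varphi^*(x,y)$.

### Previous results

On words, FO-definability is decidable [Sch65, MP71], and so is FO-separation [Hen88, PZ16]. Thomas [Tho84] asked whether FO-definability is decidable on trees. Bojańczyk and Michalewski [BM17] call this one of the major open problems in automata and logic, and it is listed as open in [BDMMP26]. The analogous problem for chain logic is conjectured in [BM17] to be decidable.

Algorithms are known for weaker classes. These include FO without the ancestor relation [BS09], locally testable languages [PS11], and piecewise testable languages [BSS12]. For full FO there are algebraic characterizations that do not yield algorithms [ÉW10, BSW12].

The closest undecidability result is due to Bojańczyk [Boj17], building on Kopczyński [Kop16]: separation by deterministic tree-walking automata without pebbles is undecidable. As [Boj17] explains, that method does not cover definability, and it fails for FO even for separation.

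### New results

**Theorem 1.** FO-definability and FO-separation of regular languages of finite trees are undecidable. Both problems are complete for the recursively enumerable sets.

**Theorem 2.** Let $\mathcal C$ be any class of tree languages with $\mathrm{FO}\subseteq\mathcal C\subseteq\mathrm{TC}$. Then definability and separation for $\mathcal C$ are undecidable. This applies to:

- chain logic;
- FO with modular counting quantifiers;
- TC and its deterministic and positive fragments;
- deterministic and nondeterministic single-head tree-walking automata with nested pebbles.

In particular, the conjecture of [BM17] on chain logic is false. FO-definability remains undecidable for binary trees over a fixed alphabet, and for unranked trees with or without sibling order (Corollary 9).

### Method

Engelfriet and Hoogeboom [EH07] translate automata with nested pebbles into logic. Their key idea is that nested lifetimes split a computation into levels. With the outer pebbles held fixed, each level can be described from the description of the next deeper level. The pebbles can therefore be eliminated one at a time.

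Our trees have a similar nested structure. A tree will describe a stack of pebbles, each carrying a bit that is hard for FO to evaluate. As in [EH07], pebbles may be lifted from a distance. A finite automaton checks only a small fingerprint of the stack. However, passing these checks for *all* $2^n$ stack contents requires a tiling of the $n\times n$ square.

If the $N\times N$ square cannot be tiled, a formula at level $N$ can name one stack content that is not the actual one. Eliminating the pebbles one at a time turns this weak information into the value of the whole tree. If all squares can be tiled, each level defeats one more quantifier. This gives undecidability of separation. A second construction reduces separation to definability.

The step from an excluded bit string to a shorter one resembles the nonspeedup argument of [BGGO93]. The use of redundancy in a tree to help a first-order formula goes back to Potthoff [Pot94].

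Sections 2–6 prove Theorem 1. They use only Ehrenfeucht–Fraïssé games, Berger's theorem, and the effective equivalence of tree automata and monadic second-order logic (MSO) [TW68]. Section 7 proves Theorem 2.

## 2. Three properties of a logic

Trees are finite, ordered and ranked. As atomic relations we use equality, the labels, and relations $x<_i y$, meaning that $y$ lies in the subtree at the $i$-th child of $x$. This vocabulary is first-order interdefinable with the usual one. A map into a finite set is *FO-definable* if each of its fibres is.

Fix a finite set $\Lambda$ of binary symbols. A *pattern* is a tree with inner labels in $\Lambda$ and leaf labels $0,1$. For a pattern $H$, let $H[u^0,u^1]$ be the result of replacing every leaf labelled $c$ by the tree $u^c$. Also fix an FO-definable map $\theta$ from patterns to $\{0,1\}$.

Our lower bounds apply to any logic $\mathcal L$ that has equivalence relations $\equiv_k$ on the trees over each alphabet, with the following properties.

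**(P1)** Each $\equiv_k$ is a congruence of finite index. The relation $\equiv_0$ relates all trees, and $\equiv_{k+1}$ refines $\equiv_k$. A language is $\mathcal L$-definable iff it is a union of $\equiv_k$-classes for some $k$.

**(P2)** For every alphabet containing $\Lambda$ and every $k$, there are patterns $H_k^0,H_k^1$ with $\theta(H_k^c)=c$ such that
$$u^0\equiv_k u^1\quad\Longrightarrow\quad H_k^0[u^0,u^1]\equiv_{k+1}H_k^1[u^0,u^1].$$

**(P3)** Fix a number $m$ and a tree $z$. Obtain $\hat s[z]$ from $s$ by giving every node $m$ additional subtrees equal to $z$, and changing its label $a$ to a symbol $\hat a$ of the appropriate rank. If $K$ is $\mathcal L$-definable, then so is $\{s:\hat s[z]\in K\}$.

**Lemma 3.** Let $\Lambda=\{\circ\}$, and let $\theta(H)=1$ iff $H$ has at least two leaves labelled $1$. Then FO satisfies (P1)–(P3), where $\equiv_k$ is agreement on sentences of quantifier rank at most $k$.

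*Proof.* (P1) is standard. For (P3), the nodes of $\hat s[z]$ are pairs of a node of $s$ and an element of a fixed finite set. The atomic relations on these pairs are definable in $s$, so formulas translate.

For (P2), take a binary tree $S$ with unlabelled leaves, large enough that three distinct leaves $p,q,r$ have the same rank-$k$ type in $S$. In $H_k^0$, label $p$ by $1$. In $H_k^1$, label $p$ and $q$ by $1$. Label all other leaves by $0$. Each node of $H_k^c[u^0,u^1]$ projects to a node of $S$.

We give a strategy for Duplicator in the $(k+1)$-round game. She answers Spoiler's first move as follows.

- If it does not project to $q$, she picks the same node in the other tree.
- If it lies in the copy of $u^0$ at $q$, she picks the corresponding node in the copy of $u^0$ at $r$.
- If it lies in the copy of $u^1$ at $q$, she picks the corresponding node in the copy of $u^1$ at $p$.

The two projections $v,v'$ have the same rank-$k$ type in $S$. If they are leaves, they carry identical trees. In the remaining $k$ rounds she matches projections by a winning strategy for $(S,v)$ and $(S,v')$. Inside the trees plugged in at $v$ and $v'$ she copies moves. Inside the trees at any other matched pair of leaves she follows a $k$-round winning strategy, which exists because $u^0\equiv_k u^1$. ∎

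The constructions in Sections 3–6 work for any $\Lambda$ and any FO-definable $\theta$.

## 3. Two regular languages

### Tilings

A *tile system* is a finite set $W$ with a horizontal and a vertical compatibility relation. By Berger's theorem [Ber66] and compactness, the following problem is complete for the recursively enumerable sets: given $W$, is there an $N\ge1$ such that the $N\times N$ square has no tiling?

Fix $W$ and put $\Gamma=W\times\{0,1\}$. A letter is *starred* if its second component is $1$. Let $\mathsf{Hor}\subseteq\Gamma^*$ consist of the words that have exactly one starred letter and whose consecutive tiles are horizontally compatible. Define $\mathsf{Ver}$ in the same way with vertical compatibility. Both languages are FO-definable.

For $n\ge1$ we have:

> **(T)** The $n\times n$ square has a tiling iff some rectangular array over $\Gamma$ with $n$ columns has all rows in $\mathsf{Hor}$ and all columns in $\mathsf{Ver}$.

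Indeed, counting stars shows that such an array is square. Conversely, star the diagonal of a tiling.

### Syntax and values

We use trees of four sorts.

- A **term** is a constant $0$ or $1$, or a **binder** $\mathsf{bind}(D,B,P)$. Here $D$ and $B$ are gates, called its *definition* and *body*, and $P$ is a table.
- A **gate** is a unary symbol $\mathsf{gate}$ above a tree with inner labels in $\Lambda$ and terms in place of its leaves. These terms are its *inputs*.
- A **table** is a list of rows, built from a binary symbol $\mathsf{cons}$ and a constant $\mathsf{nil}$.
- A **row** has the form $\gamma_1(G_1,\gamma_2(G_2,\dots,\gamma_\ell(G_\ell,\mathsf{end})\dots))$, with $\ell\ge0$, letters $\gamma_j\in\Gamma$ and gates $G_j$.

The gate $G_j$ of a row is a *$j$-cell*. Its *owner* is the binder whose table lists that row. The *tile word* of the row is $\gamma_1\cdots\gamma_\ell$. We identify an occurrence of a term or gate with its root node. The definition and body of a binder $z$ are written $D_z$ and $B_z$.

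Terms and gates have a *value* in $\{0,1\}$. A constant is its own value, and $\operatorname{val}(z)=\operatorname{val}(D_z)$ for a binder $z$. The value of a gate is $\theta$ applied to the pattern obtained by replacing its inputs by their values. The *bit word* of a row is $\operatorname{val}(G_1)\cdots\operatorname{val}(G_\ell)$.

### Stacks

Given a word in $\{0,1\}^*$ at the root, we assign a *stack* $\operatorname{st}(y)\in\{0,1\}^*$ to every term and gate $y$:

- the inputs of a gate inherit its stack;
- for a binder $z$, we put $\operatorname{st}(D_z)=\operatorname{st}(z)$ and $\operatorname{st}(B_z)=\operatorname{st}(z)\operatorname{val}(z)$;
- the stack of a $j$-cell consists of the first $j-1$ letters of the bit word of its row.

The *level* of $y$ is the length of its stack.

Informally, entering a body drops a pebble carrying the value of the binder. Each row is meant to be a copy of its owner's stack, in which case entering its $j$-cell lifts pebble $j$ and all later pebbles. An automaton cannot check that a row is a true copy, so we compare fingerprints instead.

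The *fingerprint* $\operatorname{fp}(w)$ of $w\in\{0,1\}^*$ records:

- the first letter of $w$, if there is one;
- whether $w$ contains a $1$;
- the letter immediately after the first $1$, if there is one.

There are finitely many fingerprints, and $\operatorname{fp}(wc)$ is determined by $\operatorname{fp}(w)$ and $c$.

Put $p_0=\varepsilon$ and $p_n=0^{n-1}1$ for $n\ge1$. The following facts are immediate.

**(F1)** For $n\ge0$, a word beginning with $p_n0$ and a word beginning with $p_n1$ have different fingerprints.

**(F2)** For $n\ge1$, no proper prefix or proper extension of $p_n$ has the fingerprint of $p_n$.

### Validity

A term or gate is *valid in $w$* if, when its root is given stack $w$, every binder $z$ in it satisfies these conditions.

**(V1)** $\operatorname{val}(B_z)=\operatorname{val}(D_z)$.

**(V2)** The bit word of every row of $z$ has the same fingerprint as $\operatorname{st}(z)$.

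**(V3)** If $\operatorname{st}(z)$ contains a $1$, then the tile word of every row of $z$ is in $\mathsf{Hor}$. Moreover, in this case, taking from each successive row the letter of $\Gamma$ at the first $1$ of its bit word gives a word in $\mathsf{Ver}$.

For $c\in\{0,1\}$, let $L_c$ be the set of gates that are valid in $\varepsilon$ and have value $c$.

These two languages are disjoint and effectively regular. An MSO sentence can guess all values, and the fingerprints of all stacks and of all prefixes of bit words. It verifies these guesses by their recurrences and then checks (V1)–(V3).

## 4. An untileable square gives a first-order separator

**Proposition 4.** If the $N\times N$ square has no tiling, for some $N\ge1$, then $L_0$ and $L_1$ are FO-separable.

Throughout this section we work in a tree of $L_0\cup L_1$, with the empty stack at its root.

### Scopes

For terms or gates $x,y$, write $x\rightsquigarrow_j y$ if $y$ is in the subtree of $x$ and every term and gate on the path from $x$ to $y$, including both ends, has level at least $j$.

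Let $x$ be a gate of level $n$.

- A $j$-cell is *free in $x$* if its owner $z$ satisfies $x\rightsquigarrow_j z$. This implies $j\le n$.
- The gate $x$ is *coherent* if, for all $j$, every $j$-cell free in $x$ has as its value the $j$-th letter of $\operatorname{st}(x)$.
- The *region* $\operatorname{Reg}(x)$ is the set of terms and gates $y$ of level exactly $n$ with $x\rightsquigarrow_n y$.

Levels do not depend on values. If the last cell on the path from the root to $y$, possibly $y$ itself, is a $j$-cell, then the level of $y$ is $j-1$ plus the number of binder-to-body edges after that cell. If there is no cell on the path, the level is the number of binder-to-body edges on the whole path.

Hence "$y$ has level $n$" is FO-definable for each fixed $n$. So are $\rightsquigarrow_j$, freeness and regions, for fixed indices and levels. We never need to define coherence in FO.

**Lemma 5.** Let $x$ be a coherent gate of level $n$ with stack $w$.

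(a) If $x\rightsquigarrow_n y$, then $\operatorname{st}(y)$ begins with $w$. In particular, every node of $\operatorname{Reg}(x)$ has stack $w$.

(b) Let $z\in\operatorname{Reg}(x)$ be a binder of value $c$. If some $(n+1)$-cell free in $B_z$ has value $1-c$, then $w\ne p_n$.

*Proof.* (a) Follow the path from $x$ to $y$. A step to an input, a definition or a body keeps or extends the stack. A step to a $j$-cell has $j-1\ge n$. The first $n$ cells of that row are free in $x$, so their values spell $w$. Thus the new stack again begins with $w$.

(b) Among the $(n+1)$-cells free in $B_z$ with value $1-c$, choose one whose owner $z'$ has minimum depth.

We claim that $\operatorname{st}(z')$ begins with $wc$. By (a), $\operatorname{st}(B_z)=wc$. On the path from $B_z$ to $z'$, a step to a $j$-cell has $j-1\ge n+1$. The first $n$ cells of that row are free in $x$, so they spell $w$. Its $(n+1)$-cell is free in $B_z$ and has an owner strictly above $z'$, so it has value $c$. All other steps keep or extend the stack. This proves the claim.

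The row of the chosen cell has a bit word beginning with $w(1-c)$, again by coherence of $x$. By (V2), this bit word has the same fingerprint as $\operatorname{st}(z')$. Now (F1) gives $w\ne p_n$. ∎

### Eliminating one level at a time

A *verdict of level $n$* is either a bit $c$ or an expression $\mathrm{not}(u)$ with $u\in\{0,1\}^n$. The verdict $c$ is *true at $x$* if $\operatorname{val}(x)=c$. The verdict $\mathrm{not}(u)$ is true at $x$ if $\operatorname{st}(x)\ne u$.

**Lemma 6.** For each $0\le n\le N$, there is an FO-definable map $F_n$ from gates of level $n$ to verdicts of level $n$ such that $F_n(x)$ is true at $x$ whenever $x$ is coherent.

Proposition 4 follows from this lemma. The root has level $0$ and is vacuously coherent. Since $\mathrm{not}(\varepsilon)$ is false there, $F_0$ returns the value of the root.

*Proof of Lemma 6.* We use downward induction on $n$.

**Base case: $n=N$.** If all inputs of $x$ are constants, let $F_N(x)=\operatorname{val}(x)$. This is FO-definable because $\theta$ is. Otherwise let $z$ be the leftmost input that is a binder, and use the first applicable rule:

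1. If some row of $z$ has length different from $N$, return $\mathrm{not}(p_N)$.
2. If some column of the array of tile words of $z$ is not in $\mathsf{Ver}$, take the least such column $j\le N$ and return $\mathrm{not}(0^{j-1}10^{N-j})$.
3. Otherwise return $\mathrm{not}(p_N)$.

These rules are first-order, since $N$ is fixed.

Suppose that $x$ is coherent with stack $w$. Then $\operatorname{st}(z)=w$, and the bit word of each row of $z$ agrees with $w$ at all positions that the two words have in common.

Under rule 1, some bit word is a proper prefix or extension of $w$. So $w\ne p_N$ by (V2) and (F2).

Under rule 2, all bit words equal $w$. By (V3), the first $1$ of $w$ cannot be at position $j$.

Under rule 3, some tile word is not in $\mathsf{Hor}$, by (T). By (V3), $w$ contains no $1$.

In each case the verdict is true.

**Inductive step: definition of $F_n$.** Suppose $F_{n+1}$ is given. We first define a *guess* $g(y)\in\{0,1\}$ for every term and gate $y$ of level $n$. The guess of a constant is its value. For a binder $z$, put
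$$
g(z)=\begin{cases}
d&\text{if }F_{n+1}(B_z)=d\in\{0,1\},\\
1-d&\text{if }F_{n+1}(B_z)=\mathrm{not}(ud),\ u\in\{0,1\}^n,\ d\in\{0,1\}.
\end{cases}
$$
The guess of a gate is $\theta$ applied to the guesses of its inputs. The guess of a binder does not refer to other guesses, so $g$ is FO-definable.

For a binder $z$ of level $n$, say that:

- $z$ has a *cell fault* if $g(y)\ne g(D_z)$ for some $(n+1)$-cell $y$ free in $B_z$ (such a cell has level $n$);
- $z$ is *faulty* if it has a cell fault or $g(z)\ne g(D_z)$.

If $\operatorname{Reg}(x)$ contains no faulty binder, put $F_n(x)=g(x)$. Otherwise let $z$ be the leftmost among the faulty binders of $\operatorname{Reg}(x)$ that have no faulty binder of $\operatorname{Reg}(x)$ strictly below them. Put
$$
F_n(x)=\begin{cases}
\mathrm{not}(p_n)&\text{if $z$ has a cell fault},\\
\mathrm{not}(u)&\text{if $z$ has no cell fault and }F_{n+1}(B_z)=\mathrm{not}(ud),\\
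0&\text{otherwise.}
\end{cases}
$$
This map is FO-definable.

**Inductive step: correctness.** Let $x$ be coherent with stack $w$. We first observe:

> $(*)$ If $y\in\operatorname{Reg}(x)$ and the subtree of $y$ contains no faulty binder of $\operatorname{Reg}(x)$, then $g(y)=\operatorname{val}(y)$.

This follows by induction on the size of the subtree. It holds for constants. The inputs of a gate in the region are in the region, so it holds for gates. If $y$ is a binder, then $D_y$ is in the region and $y$ is not faulty. Hence $g(y)=g(D_y)=\operatorname{val}(D_y)=\operatorname{val}(y)$.

If the region has no faulty binder, $(*)$ shows that the verdict is true.

Otherwise let $z$ be the selected binder and let $c=\operatorname{val}(z)$. The gate $D_z$ and all $(n+1)$-cells free in $B_z$ belong to $\operatorname{Reg}(x)$ and lie strictly below $z$. By $(*)$, their guesses equal their values. In particular, $g(D_z)=c$.

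If $z$ has a cell fault, one of these cells has value $1-c$. Lemma 5(b) gives $w\ne p_n$, as required.

Suppose that $z$ has no cell fault. Then all $(n+1)$-cells free in $B_z$ have value $c$. For $j\le n$, every $j$-cell free in $B_z$ is also free in $x$. By Lemma 5(a), $\operatorname{st}(B_z)=wc$. Hence $B_z$ is coherent, and the verdict $F_{n+1}(B_z)$ is true.

Since $z$ is faulty, $g(z)\ne c$. By (V1), $\operatorname{val}(B_z)=c$. So the true verdict $F_{n+1}(B_z)$ cannot be a bit. It is therefore $\mathrm{not}(ud)$ with $1-d=g(z)\ne c$, which means $d=c$. Its truth says that $wc\ne uc$. Thus $w\ne u$, and $F_n(x)=\mathrm{not}(u)$ is true. ∎

## 5. Tilings of all squares give inseparability

**Proposition 7.** Suppose $\mathcal L$ satisfies (P1) and (P2). If every square has a tiling, then $L_0$ and $L_1$ are not $\mathcal L$-separable.

*Proof.* An *$n$-template* is a term or gate in which variables $X_1,\dots,X_n$ may stand in place of gates. For templates, $s\equiv_k t$ means that $s\sigma\equiv_k t\sigma$ for every substitution $\sigma$ of trees for the variables.

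This relation is a congruence, and it is preserved by substituting a template for a variable on both sides. Property (P2) also holds for templates, because the patterns $H_k^c$ do not depend on $u^0,u^1$.

A substitution $\sigma$ *realizes* $w=w_1\cdots w_n$ if each $\sigma(X_j)$ is a gate that has value $w_j$ and is valid in $w_1\cdots w_{j-1}$. An $n$-template $s$ is *$c$-good* if, for every $w\in\{0,1\}^n$ and every $\sigma$ realizing $w$, the tree $s\sigma$ is valid in $w$ and has value $c$.

For $n\ge1$, let $P_n$ be a table whose tile words form an array with $n$ columns as in (T), and whose $j$-cells are all $X_j$. Let $P_0=\mathsf{nil}$. If $\sigma$ realizes $w$, then every row of $P_n\sigma$ has bit word $w$, and every cell is valid in its stack. A binder with stack $w$ and table $P_n\sigma$ satisfies (V2) and (V3), whatever $w$ is.

Fix $K$. For $n=K,K-1,\dots,0$ we construct $c$-good gate $n$-templates $A_n^c$, for $c=0,1$, such that
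$$A_n^0\equiv_{K-n}A_n^1 .$$
Then $A_0^c\in L_c$ and $A_0^0\equiv_K A_0^1$. Since $K$ is arbitrary, the proposition follows from (P1).

Start with $A_K^c=\mathsf{gate}(H_0^c)$, which contains no binder.

Given $A_{n+1}^0$ and $A_{n+1}^1$, put $k=K-n-1$ and define $n$-templates
$$
\begin{aligned}
u_0^c&=c,\\
D_i^c&=\mathsf{gate}\big(H_i^c[u_i^0,u_i^1]\big) &&(0\le i\le k),\\
u_{i+1}^c&=\mathsf{bind}\big(D_i^c,\ A_{n+1}^c[X_{n+1}:=D_i^c],\ P_n\big)&&(0\le i<k).
\end{aligned}
$$

*The templates $u_i^c$ and $D_i^c$ are $c$-good.* This is clear for $u_0^c$. It passes from $u_i^0,u_i^1$ to $D_i^c$ because $\theta(H_i^c)=c$.

For $u_{i+1}^c$, let $\sigma$ realize $w$. The gate $D_i^c\sigma$ has value $c$ and is valid in $w$. So extending $\sigma$ by $X_{n+1}\mapsto D_i^c\sigma$ realizes $wc$. The body of $u_{i+1}^c\sigma$ is therefore valid in $wc$ and has value $c$. This gives (V1), and the table was checked above.

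*We have $u_i^0\equiv_i u_i^1$ and $D_i^0\equiv_{i+1}D_i^1$.* The first statement is trivial for $i=0$, and for each $i$ it implies the second by (P2). For $i<k$, the second gives
$$
A_{n+1}^0[X_{n+1}:=D_i^0]\ \equiv_{i+1}\ A_{n+1}^0[X_{n+1}:=D_i^1]\ \equiv_k\ A_{n+1}^1[X_{n+1}:=D_i^1].
$$
Thus the corresponding children of $u_{i+1}^0$ and $u_{i+1}^1$ are $\equiv_{i+1}$-equivalent, and so $u_{i+1}^0\equiv_{i+1}u_{i+1}^1$.

Take $A_n^c=D_k^c$. Since $k+1=K-n$, this completes the construction. ∎

## 6. From separation to definability

**Proposition 8.** From any disjoint regular tree languages $L_0,L_1$ one can compute a regular tree language $M$ with the following properties.

(a) If $L_0,L_1$ are FO-separable, then $M$ is FO-definable.

(b) If $\mathcal L$ satisfies (P1)–(P3) and $M$ is $\mathcal L$-definable, then $L_0,L_1$ are $\mathcal L$-separable.

The idea is to write the run of an automaton into the tree, recursively using trees of $L_0$ and $L_1$ as the bits.

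*Proof.* Take a complete deterministic bottom-up automaton over the alphabet $\Sigma$ of $L_0,L_1$. Let it have state set $Q$ and disjoint subsets $Q_0,Q_1$ that accept $L_0,L_1$. With fresh symbols, define new sorts of trees:

- a *term* is $0$, $1$ or $\mathsf{box}(S)$, where $S$ is an annotated tree;
- an *annotated tree* is $\hat a(S_1,\dots,S_r,(G_q)_{q\in Q})$, where $a\in\Sigma$ has rank $r$, the $S_i$ are annotated trees, and the $G_q$ are gates;
- a *gate* is built from terms as in Section 3.

Call $G_q$ the *$q$-flag* of its parent. The *core* of $\mathsf{box}(S)$ is the $\Sigma$-tree obtained from $S$ by deleting the flags and removing the hats. A box has value $1$ if its core is in $L_1$, and value $0$ otherwise. Constants and gates are evaluated as before.

A term is *correct* if every box in it satisfies two conditions:

- its core is in $L_0\cup L_1$;
- at each node of its core, the $q$-flag has value $1$ exactly when $q$ is the state of the automaton at that node.

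Let $M$ be the set of correct terms of value $1$. This is an MSO definition, so $M$ is effectively regular.

(a) Let $\varphi$ be an FO sentence that is true on $L_1$ and false on $L_0$. Define the guess of a box as the truth value of $\varphi$ on its core. The core consists of the nodes reached from the box without entering a gate, so this guess is FO-definable by relativization. The guess of a constant is its value. The guess of a gate is $\theta$ applied to the guesses of its inputs.

An FO sentence can state that:

1. the tree is a well-formed term;
2. at each node labelled $\hat a$, exactly one flag has guess $1$, and its index is called the *claimed state*;
3. the claimed states obey the transitions of the automaton;
4. the claimed state at the root of each core is in $Q_0\cup Q_1$;
5. the whole term has guess $1$.

In a correct term all guesses equal the values. So every tree in $M$ satisfies the sentence.

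Conversely, suppose the sentence holds. By 3 and determinism, the claimed states are the actual states. By 4, every core is in $L_0\cup L_1$, so all guesses equal the values. By 2 and 5, the tree is in $M$.

(b) Suppose $M$ is a union of $\equiv_K$-classes but $L_0,L_1$ are not $\mathcal L$-separable. Use the notation of (P3) with $m=|Q|$.

For $\Sigma$-trees, put $s\sim t$ if $\hat s[z]\equiv_K\hat t[z]$ for every tree $z$ over the new alphabet. It suffices to test one $z$ from each $\equiv_K$-class. By (P1) and (P3), the relation $\sim$ has finitely many classes, and every union of them is $\mathcal L$-definable. Inseparability therefore gives $s_0\in L_0$ and $s_1\in L_1$ with $s_0\sim s_1$.

Put $u_0^c=c$ and $D_i^c=\mathsf{gate}(H_i^c[u_i^0,u_i^1])$. Let $u_{i+1}^c$ be the box with core $s_c$ in which, at each node, the flag of the actual state is $D_i^1$ and all other flags are $D_i^0$. By induction, $u_i^c$ is correct and has value $c$.

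Suppose $u_i^0\equiv_i u_i^1$ and $i<K$. Then $D_i^0\equiv_{i+1}D_i^1$ by (P2), and hence
$$
u_{i+1}^0\ \equiv_{i+1}\ \mathsf{box}(\hat s_0[D_i^0])\ \equiv_K\ \mathsf{box}(\hat s_1[D_i^0])\ \equiv_{i+1}\ u_{i+1}^1 .
$$
By induction, $u_K^0\equiv_K u_K^1$. But $u_K^1\in M$ and $u_K^0\notin M$, a contradiction. ∎

**Proof of Theorem 1.** Take $\Lambda$ and $\theta$ from Lemma 3. Given a tile system, compute $L_0,L_1$ as in Section 3, and then $M$. By Propositions 4, 7 and 8, the following are equivalent:

- some square has no tiling;
- $L_0,L_1$ are FO-separable;
- $M$ is FO-definable.

So both problems are hard for the recursively enumerable sets. Both are also recursively enumerable: enumerate all FO sentences, convert each to an automaton, and test the required inclusions. ∎

**Corollary 9.** FO-definability is undecidable for trees over a fixed alphabet with two binary symbols and one constant. It is also undecidable for unranked trees with the ancestor relation, with or without sibling order.

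*Proof.* Use binary symbols $a,b$ and a constant $e$, and build lists from $b$ and $e$. Encode a node carrying the $i$-th letter of the original alphabet as $a(\ell,\ell')$. Here $\ell$ is a list of $i$ copies of $e$, and $\ell'$ lists the codes of its subtrees.

For a given original alphabet, the set of codes is FO-definable. A tree is first-order interpretable in its code, on the $a$-nodes. The code is first-order interpretable in boundedly many copies of the tree. Hence $M$ is FO-definable iff its set of codes is, and that set is effectively regular.

For unranked trees, add each node's child number to its label, and close $M$ under reordering siblings. The result is effectively regular. If $M$ is FO-definable, the result is definable from labels and the ancestor relation alone. Conversely, any definition of the result, even one using sibling order, gives a definition of $M$ by restriction to the correctly ordered trees. ∎

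## 7. Transitive closure and nested pebbles

We now show that TC satisfies (P1)–(P3) for a suitable FO-definable $\theta$. A *tree-walking automaton* is a nondeterministic finite automaton with one head that moves along edges and reads labels and child numbers. We use three published results.

**State elimination** [EH07, Lemma 5.1(2)]. Let $Q$ be a finite set and let $\varphi_{p,q}(x,y)$, for $p,q\in Q$, be TC formulas, possibly with parameters. Put an edge from $(p,x)$ to $(q,y)$ when $\varphi_{p,q}(x,y)$ holds. Then, for all $p,q$, reachability from $(p,x)$ to $(q,y)$ is TC-definable.

**Walking along definable relations** [BE97]. Every MSO-definable binary relation on the nodes of trees is the relation between the start and end nodes of the accepting runs of a tree-walking automaton that may test unary MSO formulas at its current node.

**A hard first-order language** [BC08; see also EH07, Example 2.1]. In a tree over a binary symbol $\circ$ and constants $0,1$, call a node *branching* if both its subtrees contain a $1$. Let $\mathsf{Ev}$ be the set of trees in which every leaf labelled $1$ has an even number of branching ancestors. No tree-walking automaton accepts $\mathsf{Ev}$. However, $\mathsf{Ev}$ is FO-definable [Pot94, BC08].

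The strategy of lifting the last result one nesting level at a time comes from [BSSS06, tCS10]. We prove the version we need.

### 7.1 Ranks and composition

Replace quantifiers and transitive closure by one operator
$$\mathsf R(\alpha(x),\varphi(x,y),\beta(y)).$$
It binds $x,y$ and allows other free variables. It asserts that there are nodes $v_0,\dots,v_m$, with $m\ge0$, such that $\alpha(v_0)$, $\beta(v_m)$ and all $\varphi(v_i,v_{i+1})$ hold. This operator is expressible in TC, and it expresses both $\exists$ and transitive closure.

The *rank* of a formula is its nesting depth of $\mathsf R$. For a fixed alphabet, rank and set of free variables, there are finitely many formulas up to equivalence. Let $\equiv_k$ be agreement on formulas of rank at most $k$.

An *$\mathsf R$-formula* is one whose outermost operator is $\mathsf R$. For trees with distinguished nodes, write $(s,\bar a)\preceq_k(t,\bar b)$ if they satisfy the same atomic formulas and every $\mathsf R$-formula of rank at most $k$ true in the first is true in the second.

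Then $\equiv_k$ means $\preceq_k$ in both directions. Also $\preceq_{k+1}$ implies $\equiv_k$, since any formula $\psi$ is equivalent to $\mathsf R(\psi,\mathrm{false},\mathrm{true})$ with fresh bound variables.

A *context* is a tree with one hole.

**Lemma 10.** Let $C$ be a context with distinguished nodes $\bar c$ other than the hole. If $(s,\bar a)\preceq_k(t,\bar b)$, then $(C[s],\bar c\bar a)\preceq_k(C[t],\bar c\bar b)$.

*Proof.* We use induction on $k$. The atomic relations between a node of $C$ and a node of the inserted tree do not depend on the latter node. This settles atomic formulas and the case $k=0$.

Let $k>0$. By induction, the truth of a formula of rank below $k$ depends only on its arguments in $C$ and on the rank-$(k-1)$ type of its other arguments in the inserted tree.

Suppose $\mathsf R(\alpha,\varphi,\beta)$ has rank at most $k$ and holds in $(C[s],\bar c\bar a)$. A disjunction of types gives a formula $\varphi'$ of rank below $k$ that defines the restriction of $\varphi$ to the inserted tree, in both $(s,\bar a)$ and $(t,\bar b)$.

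Take a witnessing sequence, and consider a maximal segment of it inside $s$. Let $\tau,\tau'$ be the rank-$(k-1)$ types of its endpoints in $(s,\bar a)$. Then $\mathsf R(\tau,\varphi',\tau')$ holds in $(s,\bar a)$, and hence in $(t,\bar b)$. Replace the segment by a witness in $t$, and do this for every such segment.

The endpoint types are preserved. So the steps involving nodes of $C$, and the conditions $\alpha,\beta$, still hold. We obtain a witness in $C[t]$. ∎

This proves (P1). Property (P3) follows as in Lemma 3. To translate a transitive closure, treat the finite component of a node of $\hat s[z]$ as a state and apply state elimination. It remains to prove (P2).

### 7.2 Shape tests

A *$\circ$-pattern* is a pattern whose only inner label is $\circ$. Its *shape* is obtained by relabelling all leaves with $0$. A *shape automaton* is a tree-walking automaton on $\circ$-patterns that may also test finitely many unary MSO formulas, evaluated in the shape at its current node.

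The languages of shape automata are closed under finite unions and intersections. For an intersection, run the automata one after another.

**Lemma 11.** No shape automaton accepts $\mathsf{Ev}$.

*Proof.* We pad the input so that the tests give no information. This is a simple version of the pattern technique of [BC08].

Given a shape automaton, take a deterministic bottom-up automaton on shapes with at most one marked node, whose root state determines all the tests at that node. The contexts of unmarked shapes induce a finite monoid $\mathcal M$ of maps on its states. Choose an idempotent $e$ in the minimal ideal of $\mathcal M$, induced by a context $E$. Then $e\mathcal Me$ is a group with identity $e$.

Put
$$\Delta'(x,y)=E[\circ(E[x],E[y])],\qquad d=\Delta'(0,0).$$
The contexts $\Delta'(\square,0)$ and $\Delta'(0,\square)$ induce elements $\lambda,\rho$ of this group. Choose contexts $C_\lambda,C_\rho$ that induce their inverses, and put
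$$\Delta(x,y)=\Delta'(C_\lambda[x],C_\rho[y]).$$

Let $q_0$ be the state of the leaf $0$. The state of $d$ is $q_d=\lambda(q_0)=\rho(q_0)$, and $e(q_d)=q_d$. Both $C_\lambda[d]$ and $C_\rho[d]$ have state $e(q_0)$. As $e$ is idempotent, $\Delta(\square,d)$ induces $\lambda\lambda^{-1}=e$, and $\Delta(d,\square)$ induces $\rho\rho^{-1}=e$.

Pad a $\circ$-pattern $s$ as follows. Replace each inner node by $\Delta$. Replace each leaf by a copy of $d$ whose leftmost leaf carries the original label. Put $E$ on top. All added leaves are labelled $0$, so padding preserves both membership and nonmembership in $\mathsf{Ev}$.

In the padded shape, the subtree corresponding to any node of $s$ has state $q_d$, and the context above it induces $e$. So the answer to a test depends only on the position of the node within its piece $E$, $\Delta$ or $d$.

An ordinary tree-walking automaton on $s$ can keep this position in its state and simulate the shape automaton on the padded tree. If the shape automaton accepted $\mathsf{Ev}$, so would the ordinary one, contradicting [BC08]. ∎

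**Lemma 12.** Let $u^0\equiv_k u^1$, and let $\psi$ be an $\mathsf R$-sentence of rank at most $k+1$. Then a shape automaton accepts the set of $\circ$-patterns $s$ such that $s[u^0,u^1]\models\psi$.

*Proof.* Write $\psi=\mathsf R(\alpha,\varphi,\beta)$. Represent a node of $s[u^0,u^1]$ by a pair $(v,\pi)$, where $v$ is a node of $s$. If $v$ is a leaf labelled $c$, then $\pi$ specifies $c$ and a node of $u^c$. Otherwise $\pi$ is a dummy symbol. There are finitely many possible $\pi$.

By Lemma 10, the truth of $\varphi((v,\pi),(v',\pi'))$ does not change when all leaves of $s$ other than $v,v'$ are relabelled $0$. For fixed $\pi,\pi'$, it is therefore a property of the shape and of $v,v'$.

This property is MSO-definable. Indeed, $\varphi$ is expressible in MSO, and the tree resulting from the relabelling is interpretable in boundedly many copies of the shape, with parameters $v,v'$. By [BE97], a walk with shape tests computes the relation. In the same way, $\alpha$ and $\beta$ become shape tests.

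The automaton guesses a witnessing sequence one step at a time. It keeps $v$ under its head and $\pi$ in its state, and checks that $\pi$ agrees with the actual label of $v$. ∎

### 7.3 Property (P2)

Let $\Lambda=\{\circ,\bullet\}$. The *blocks* of a pattern are its maximal subtrees without $\bullet$, listed from left to right. Put $\theta(H)=1$ iff some block outside $\mathsf{Ev}$ has no neighbouring block outside $\mathsf{Ev}$. Since $\mathsf{Ev}$ is FO-definable, so is $\theta$.

**Lemma 13.** With this $\theta$, TC satisfies (P2).

*Proof.* Fix the alphabet and $k$. Consider all sets of patterns of the form
$$\{H:H[u^0,u^1]\models\psi\},$$
where $u^0\equiv_k u^1$ and $\psi$ is an $\mathsf R$-sentence of rank at most $k+1$. By (P1) there are finitely many such sets, say $K_1,\dots,K_m$.

Write $H\preceq H'$ if every $K_i$ containing $H$ contains $H'$. By Lemma 10, this preorder is preserved by pattern contexts.

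There are $\circ$-patterns $s\in\mathsf{Ev}$ and $t\notin\mathsf{Ev}$ with $s\preceq t$. Otherwise $\mathsf{Ev}$ would be a finite union of intersections of the $K_i$, restricted to $\circ$-patterns. That would contradict Lemmas 11 and 12.

Choose $\ell$ with $2\ell>m$, and fix a tree of $\bullet$-nodes with $3\ell$ leaves. Put $s$ at every leaf. Going through the consecutive triples of leaves from left to right, change each triple in two steps:
$$sss\ \longrightarrow\ tss\ \longrightarrow\ tts .$$
This gives a $\preceq$-increasing sequence with $2\ell$ steps. Each step changes $\theta$, since it either creates or removes the only isolated $t$.

The collection of sets $K_i$ containing the current pattern can grow at most $m$ times. So two consecutive patterns belong to exactly the same $K_i$. Name them $H_k^0,H_k^1$ according to their $\theta$-values. They satisfy (P2). ∎

### 7.4 Proof of Theorem 2

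Construct $L_0,L_1$ and $M$ using the map $\theta$ of Section 7.3. By Propositions 4, 7 and 8:

- if some square has no tiling, then $L_0,L_1$ are FO-separable and $M$ is FO-definable;
- otherwise $L_0,L_1$ are not TC-separable and $M$ is not TC-definable.

This proves undecidability for every class between FO and TC. It remains to check that the listed classes lie in this interval.

For the fragments of TC this holds by definition. Deterministic and nondeterministic single-head automata with nested pebbles capture the deterministic and positive fragments, respectively [EH07, Theorem 5.3 and Corollary 5.6].

A modular counting quantifier can be evaluated by visiting the nodes in preorder with a finite counter. State elimination expresses this in TC.

Chain logic extends FO by quantification over sets that are linearly ordered by the ancestor relation. We show by induction on $k$ that the rank-$k$ chain-logic type of the subtree at a node is TC-definable. The rank-$(k+1)$ type of a tree $t$ is determined by the rank-$k$ types of the structures $(t,X)$, as $X$ ranges over chains. Each chain lies on a root-to-leaf path. By the standard composition of types, a finite automaton computes the rank-$k$ type of $(t,X)$ by walking up that path. It reads the labels, the child numbers, membership in $X$, and the rank-$k$ types of the subtrees off the path. It can guess $X$ as it walks, and its steps are TC-definable by induction. State elimination completes the induction. ∎

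Theorem 2 does not cover tree-walking automata without pebbles, because they do not accept all FO-definable languages. We do not settle their definability problem.
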